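# Rational pseudodifference symbols of complex degree and the Gromov–Witten theory of toric Calabi–Yau strips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the all-genus descendant potential of a toric Calabi–Yau threefold of strip type is a tau function of the 2D Toda hierarchy. Its Lax operator is a rational pseudodifference symbol whose degree is the equivariant parameter, and the dependence on the descendants is governed by Hamiltonian Lax equations. Passing to integer degree, we prove the conjecture of Brini, Carlet, Romano and Rossi on rational reductions of the Toda hierarchy.

## 1. Introduction

The equivariant Gromov–Witten theory of $\mathbb P^1$ is governed by the 2D Toda hierarchy [OP]. An analogue for Calabi–Yau threefolds was proposed by Brini [B], who conjectured that the descendant potential of the resolved conifold with the antidiagonal torus action solves the Ablowitz–Ladik hierarchy. Brini, Carlet, Romano and Rossi [BCRR] extended the conjecture to the toric resolution $Y_{a,b}$ of $\mathcal O(-a)\oplus\mathcal O(-b)\to\mathbb P(a,b)$. They observed that the Toda flows preserve the constraint
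$$L_1^{a+m}=D^mAB^{-1},\qquad L_2^{b+m}=BA^{-1}D^{-m},\tag{1.1}$$
where $D$ is the shift operator, $A=D^a+\dots+A_0$ and $B=1+\dots+B_bD^{-b}$. Their conjecture says that the all-genus descendant potential of $Y_{a,b}$, for a circle action labelled by the integer $m$, is the logarithm of a tau function of this reduction. They proved it in genus zero and checked it in genus one.

Several results point in this direction. For $\mathbb C^3$ one gets cubic Hodge integrals, which solve the fractional Volterra hierarchy [LYZZ, T2]. Takasaki [T1] showed that the open amplitude of a strip with branes on its two outer legs is a tau function of a rational reduction. The times of these branes account for descendants at the two extreme fixed points only. For a threefold with at most two fixed points and generic weights, our Theorem 3.1 is therefore close to what these papers give. They do not cover descendants at inner fixed points, nor the passage to the resonant weights in (1.1). Bihamiltonian methods have been applied to the Ablowitz–Ladik hierarchy [LWZ] and to the reductions of type $(n,1)$ [QZ]. To our knowledge the conjecture has remained open in general.

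Our starting point is the construction of Pirozerski and Semenov-Tian-Shansky [PS]. They let the degree $\alpha$ of a pseudodifference symbol be a generic complex number, define complex powers through the exponential map, and make the Lax equations Hamiltonian by a correction involving $(D^\alpha+1)/(D^\alpha-1)$. We identify $\alpha$ with the equivariant parameter. For an arbitrary strip with $N$ fixed points and arbitrary descendant insertions, we prove that the Lax operator has the form
$$L=(1+b_1D^{-1})^{\pm1}\cdots(1+b_ND^{-1})^{\pm1}D^\alpha .\tag{1.2}$$
Each fixed point contributes one zero or one pole. The factors are glued by solving a Riemann–Hilbert problem over the Novikov ring.

The zeros and poles of (1.2) bound $N+1$ annuli, and each annulus carries its own fractional powers of $L$. In Section 4 we show that the resulting Lax equations are Hamiltonian and describe the dependence on all descendants. Integer degrees are treated last, in Section 5, where we obtain (1.1). The geometric input consists of virtual localization and the formula of Liu, Liu and Zhou for two-partition Hodge integrals.

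## 2. Descendant potentials of toric strips

### 2.1. Notation

Let $K=\mathbb C(\alpha)$, $q=e^\varepsilon$, $[k]=q^{k/2}-q^{-k/2}$ and $R=K[n]((\varepsilon))$. An element of $R$ is determined by its values at integer $n$. For $\beta\in K$ we put
$$D^\beta f=f^{[\beta]}D^\beta,\qquad f^{[\beta]}(n)=f(n+\beta).$$
If $Y=\sum Y_jD^j$, then $Y_+$ and $Y_-$ are its parts with $j\ge0$ and $j<0$, and $\operatorname{Res}Y=Y_0$. Schur functions $s_\nu(p)$ are written in power sums, and $\kappa_\nu=\sum\nu_i(\nu_i-2i+1)$.

A *dressing pair* consists of $W=1+\sum_{j>0}w_jD^{-j}$ and $\bar W=\sum_{j\ge0}\bar w_jD^j$ with $\bar w_0$ invertible. For integer $n$ these are triangular matrices. They act, up to a scalar, on the wedge space with basis
$$|\nu,n\rangle=e_{n+\nu_1-1}\wedge e_{n+\nu_2-2}\wedge\cdots,\qquad De_m=e_{m-1}.$$
We say that the pair *represents* a series $\tau=\sum\tau_{\nu\mu}(n)s_\nu(p)s_\mu(\bar p)$ if
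$$\tau_{\nu\mu}(n)=\mathrm{const}\cdot\langle\nu,n|W^{-1}\bar W|\mu,n\rangle\tag{2.1}$$
with an invertible constant. The right-hand side is a finite sum of products of minors.

We use the following standard facts [UT]. A represented series is a tau function of the 2D Toda hierarchy, and
$$W=\sum_{j\geq 0}(-1)^j\frac{\tau_{(1^j)\emptyset}(n)}{\tau_{\emptyset\emptyset}(n)}D^{-j},\qquad 
\bar W=\sum_{j\geq 0}\frac{\tau_{\emptyset(j)}(n+1)}{\tau_{\emptyset\emptyset}(n)}D^{j}.\tag{2.2}$$
The shifted series $\tau(p+s,\bar p)$ is represented by $(U,\bar U\bar W)$, where
$$\exp\Big(\sum s_kD^k/k\Big)W^{-1}=U^{-1}\bar U.\tag{2.3}$$
In particular, the derivative $k\,\partial/\partial p_k$ acts by
$$\dot WW^{-1}=-(WD^kW^{-1})_-,\qquad \dot{\bar W}\bar W^{-1}=(WD^kW^{-1})_+ .\tag{2.4}$$
Symmetric statements hold for $\bar p$. Multiplying $\tau$ by $e^{c+c'n}$ only multiplies $\bar W$ by a constant.

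### 2.2. The potential and its Toda times

A *strip* $X$ is a smooth toric Calabi–Yau threefold whose diagram is a triangulated lattice trapezoid of height one. It is determined by the signs $\sigma_1,\dots,\sigma_N$ which record the orientations of the triangles. Its fixed points $P_1,\dots,P_N$ are joined by a chain of rational curves. The $i$-th curve has normal bundle $\mathcal O\oplus\mathcal O(-2)$ if $\sigma_i=\sigma_{i+1}$, and $\mathcal O(-1)^{\oplus2}$ otherwise. For $Y_{a,b}$ the first $a$ signs are $+$ and the last $b$ are $-$.

We let the Calabi–Yau torus act at $P_i$ with tangent weights
$$(\alpha_{i-1},\,-\alpha_i,\,-\sigma_i),\qquad \alpha_0=\alpha,\quad \alpha_i=\alpha_{i-1}-\sigma_i .$$
Here $-\alpha_i$ is the weight along the $i$-th curve. By homogeneity, this normalization loses no information. With $\lambda=\varepsilon/\sqrt{-1}$, the descendant potential is
$$F(t)=\sum_{g,r,d}\frac{\lambda^{2g-2}Q^d}{r!}\langle t(\psi),\dots,t(\psi)\rangle_{g,r,d},$$
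where the constants with $r=d=0$ are omitted. We put $\mathsf Q_i=Q_1\cdots Q_{i-1}$.

By localization [GP], a given correlator involves $t|_{P_i}(z)$ only through a finite jet at $z=0$ and finitely many values at the points $-\alpha_{i-1}/d$ and $\alpha_i/d$, $d\geq1$. It therefore makes sense for rational functions of $z$ which are regular at these points. We use the functions
$$c^i_k=-\sigma_i\varepsilon\,\Delta_k(\alpha_{i-1},-\alpha_i)\frac{[P_i]}{\alpha_{i-1}/k-z},\qquad
\bar c^{\,i}_k=-\sigma_i\varepsilon\,\Delta_k(-\alpha_i,\alpha_{i-1})\frac{[P_i]}{-\alpha_i/k-z},$$
where
$$\Delta_k(w,w')=\frac1{w\,k!}\prod_{j=1}^{k-1}\Big(j+\frac{kw'}w\Big).$$
These are the usual disc insertions. A *background* $t$ is a linear combination, with formal variables as coefficients, of polynomials in $z$ with values in equivariant cohomology and of the functions $c_k^i/\varepsilon$, $\bar c_k^{\,i}/\varepsilon$.

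**Lemma 2.1.** *Any finite set of the above Taylor coefficients and values of $t|_{P_i}$ is linearly independent on the span of $c^i_k/\varepsilon$, $k\ge1$.*

*Proof.* A nontrivial combination of them, applied to $1/(u-z)$, is a nonzero rational function of $u$. It cannot vanish at all the points $u=\alpha_{i-1}/k$, and $\Delta_k\ne0$ in $K$. ∎

Define the unstable correlators by
$$\Big\langle\frac{[P_i]}{u-\psi}\Big\rangle=u,\qquad \Big\langle\frac{[P_i]}{u-\psi},\,t(\psi)\Big\rangle=t|_{P_i}(-u).$$
Put $t_n=t+\varepsilon n\cdot1$ and $c=\sum p_kc_k^1+\sum\bar p_k\mathsf Q_N^{-k}\bar c_k^{\,N}$. Our main object is
$$\tau_X(t;n,p,\bar p)=\exp\Big(F(t_n+c)+\lambda^{-2}\big(\langle c\rangle+\langle c,t_n\rangle+\tfrac12\langle c,c\rangle\big)\Big).\tag{2.5}$$
At $p=\bar p=0$ it equals $\exp F(t_n)$. It follows from the definition that
$$\tau_X(t;n,p+s,\bar p)=e^{c'+c''n}\,\tau_X\Big(t+\sum s_kc^1_k;n,p,\bar p\Big),\tag{2.6}$$
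with $c',c''$ independent of $n,p,\bar p$. The same holds for shifts of $\bar p$. A statement about Lax operators proved at $p=\bar p=0$ for all backgrounds thus holds for all Toda times.

### 2.3. A single fixed point

**Proposition 2.2.** *Let $N=1$ and $\sigma=\sigma_1$. For every background, $\tau_X$ is represented by a dressing pair. The operators $WD^{\alpha_0}W^{-1}$ and $\bar WD^{\alpha_1}\bar W^{-1}$ are the expansions, in $D^{-1}$ and in $D$ respectively, of one symbol $(1+aD^{-1})^\sigma D^{\alpha_0}$ with $a$ invertible.*

*Proof.* The second assertion is equivalent to
$$WD^{\sigma\alpha_0}W^{-1}=\bar WD^{\sigma\alpha_1}\bar W^{-1}.\tag{2.7}$$
Indeed, both sides of (2.7) can then contain only the powers $D^{\sigma\alpha_0}$ and $D^{\sigma\alpha_0-1}$, with invertible coefficients.

We begin with $t=0$. The theorem of Liu, Liu and Zhou [LLZ], in the skew Schur form of [Z], states that
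$$\tau_{\nu\mu}(0)=q^{\kappa_\nu/2\alpha_0-\kappa_\mu/2\alpha_1}\sum_\eta s_{\nu/\eta}(\rho)\,s_{\mu/\eta}(\rho),\qquad p_k(\rho)=\frac{\sigma(-1)^{k-1}}{[k]}.\tag{2.8}$$
To compare the notation, take $\sigma=1$ and rescale the weights to $(1,\theta,-1-\theta)$, with $\theta=-\alpha_1/\alpha_0$. Every term of (2.5) is invariant under this rescaling, and the exponents in (2.8) become $\kappa_\nu(\theta+1)/2$ and $\kappa_\mu(\theta^{-1}+1)/2$. For $\sigma=-1$ our insertions carry an extra sign. It transposes the partitions and leads to the same formula.

By the string equation, inserting $\varepsilon n\cdot 1$ multiplies $p_k$ by $q^{nk/\alpha_0}$ and $\bar p_k$ by $q^{-nk/\alpha_1}$. It also multiplies $\tau_X$ by
$$q^{(1/\alpha_0-1/\alpha_1)n^3/6+cn},$$
where the cubic term comes from genus zero and the linear term from genus one. Put
$$G_\beta=q^{(n+1/2)^2/2\beta},\qquad E(u)=\exp\sum_{k\geq1}\frac{(-1)^{k-1}u^k}{k[k]}.$$
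The matrix $G_\beta$ acts on $|\nu,n\rangle$ by $q^{(\kappa_\nu/2+n|\nu|+n^3/6-n/24)/\beta}$. Hence, up to a constant factor in $\bar W$, the series $\tau_X$ is represented by
$$W=G_{\alpha_0}E(D^{-1})^{-\sigma}G_{\alpha_0}^{-1},\qquad \bar W=G_{\alpha_0}E(D)^\sigma G_{\alpha_1}^{-1}.\tag{2.9}$$
Let $y=q^{n+1/2}$. We have
$$G_\beta^{-1}D^\beta G_\beta=q^{\beta/2}yD^\beta,\qquad yDy^{-1}=q^{-1}D,\qquad E(q^{1/2}u)=(1+u)E(q^{-1/2}u).$$
After conjugation by $G_{\alpha_0}^{-1}$, the two operators in the proposition therefore become
$$(1+q^{1/2}D^{-1})^\sigma q^{\alpha_0/2}yD^{\alpha_0}\quad\text{and}\quad(1+q^{-1/2}D)^\sigma q^{\alpha_1/2}yD^{\alpha_1}.$$
These agree, since $\alpha_0=\alpha_1+\sigma$. We get $a=q^{1/2+n/\alpha_0}$. This computation of the initial value follows [T1, T2].

Now let $t=\sum s_kc_k^1$. By (2.6) and (2.3), the new pair is $(U,\bar U\bar W)$ up to a constant, and $\bar UW=U\exp(\sum s_kD^k/k)$. Conjugating (2.7) by $\bar U$ gives (2.7) for the new pair.

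For a general background, define $W,\bar W$ by (2.2). Divide (2.1) by its instance $\nu=\mu=\emptyset$. Every coefficient of the resulting identities, and of (2.7), is a polynomial in finitely many Taylor coefficients and values of $t$. By Lemma 2.1 these identities follow from the case just treated. ∎

### 2.4. Gluing

Let $\tau^i$ be the series (2.5) for $\mathbb C^3$ with the weights at $P_i$ and the background $t|_{P_i}$.

**Proposition 2.3.** *We have*
$$(\tau_X)_{\nu_0\nu_N}=\sum_{\nu_1,\dots,\nu_{N-1}}\ \prod_{i=1}^N\mathsf Q_i^{|\nu_{i-1}|-|\nu_i|}\,\tau^i_{\nu_{i-1}\nu_i}.\tag{2.10}$$

*Proof.* In the localization formula [GP], a vertex at $P_i$ contributes a correlator of $\mathbb C^3$. Each adjacent edge of degree $d$ and tangent weight $w$ gives an insertion $[P_i]/(w/d-\psi)$. Unstable vertices are evaluated by the conventions preceding (2.5).

Consider an edge of degree $d$ over the $i$-th curve, and put $w=-\alpha_i$. The moving part of $H^0$ of the tangent bundle has Euler class $(-1)^d(d!)^2(w/d)^{2d}$. The normal bundle contributes
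$$\prod_{j=1}^{d-1}\Big(\alpha_{i-1}+\frac{jw}d\Big)\Big(-\sigma_i+\frac{jw}d\Big)\qquad\text{or}\qquad-\sigma_i\prod_{j=1}^{2d-1}\Big(\alpha_{i-1}+\frac{jw}d\Big),$$
according as $\sigma_{i+1}=-\sigma_i$ or $\sigma_{i+1}=\sigma_i$. Both expressions equal
$$\sigma_i\sigma_{i+1}(-1)^d\Big(\frac wd\Big)^{2d-2}\prod_{j=1}^{d-1}\Big(j+\frac{d\alpha_{i-1}}w\Big)\Big(j+\frac{d\alpha_{i+1}}w\Big).$$
With the factor $\lambda^2Q_i^d/d$ included, the weight of the edge is
$$\sigma_i\sigma_{i+1}\,\varepsilon^2d\,Q_i^d\,\Delta_d(-\alpha_i,\alpha_{i-1})\,\Delta_d(\alpha_i,-\alpha_{i+1}).$$
The sum over graphs is therefore obtained by applying
$$\exp\sum_{i,d}d\,Q_i^d\,\frac{\partial^2}{\partial\bar p^{\,i}_d\,\partial p^{i+1}_d}$$
to $\prod\tau^i$ and setting the inner variables to zero. This is the Hall pairing, for which Schur functions are orthonormal. ∎

## 3. Rational symbols of complex degree

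### 3.1. The Lax operator of a strip

Let $\mathcal R$ be the ring of series in Laurent monomials in $Q$ with coefficients in $R[[t]]$. We require the total degrees to be bounded below, with finitely many monomials in each degree. Let $v$ denote the lowest total degree. By a *unit* we mean an element whose lowest part is a monomial times an invertible element of $R[[t]]$. Put $C_j=\prod_{i\le j}\mathsf Q_i^{\sigma_i}$.

**Theorem 3.1.** *For every strip and every background, $\tau_X$ is a tau function of the 2D Toda hierarchy, represented by a pair $(W,\bar W)$. There are units $b_i$ with $v(b_i)=i-1$ such that the symbol*
$$L=(1+b_1D^{-1})^{\sigma_1}\cdots(1+b_ND^{-1})^{\sigma_N}D^\alpha\tag{3.1}$$
*expands in $D^{-1}$ to $WD^\alpha W^{-1}$ and in $D$ to $C_N\bar WD^{\alpha_N}\bar W^{-1}$. At $t=0$ one has*
$$b_i=\mathsf Q_i\,q^{1/2+n/\alpha}.\tag{3.2}$$

The proof occupies the rest of this section.

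### 3.2. Symbols on annuli

For real $\rho$, let $\mathcal A_\rho$ be the algebra of two-sided series $Y=\sum Y_jD^j$ over $\mathcal R$ such that $v(Y_j)+j\rho\to\infty$ as $|j|\to\infty$. It is complete with respect to $v_\rho(Y)=\min_j(v(Y_j)+j\rho)$.

Let $I$ be an open interval. We call $Y$ *small on $I$* if $Y\in\mathcal A_\rho$ and $v_\rho(Y)>0$ for all $\rho\in I$. The series $uD^m(1+Y)$, with $u$ a unit, $m\in\mathbb Z$ and $Y$ small, form a group $\mathcal G_I$. If $a$ is a unit and $v(a)\notin I$, then $1+aD^{-1}\in\mathcal G_I$. The next two lemmas are versions of Birkhoff factorization and Weierstrass preparation.

**Lemma 3.2.** *An element of $\mathcal G_I$ with $m=0$ can be written as $V^{-1}\bar V$, where $(V,\bar V)$ is a dressing pair, $V\in\mathcal G_{(-\infty,\sup I)}$ and $\bar V\in\mathcal G_{(\inf I,\infty)}$.*

*Proof.* Write the element as $(1+Y)u$. The equation $Z=-((1+Z)Y)_-$ is solved by an iteration which converges for every $\rho\in I$. Take $V=1+Z$. A small series in negative powers of $D$ stays small when $\rho$ decreases. A small series in nonnegative powers stays small when $\rho$ increases. ∎

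**Lemma 3.3.** *Let $U\in\mathcal G_I$, $\sigma=\pm1$, and let $a$ be a unit with $r=v(a)\in I$. There are a unit $b$ with $v(b)=r$ and an element $U'\in\mathcal G_I$ such that*
$$U(1+aD^{-1})^\sigma=(1+bD^{-1})^\sigma U'$$
*in $\mathcal A_\rho$ for all $\rho\in I\setminus\{r\}$.*

*Proof.* Conjugation by $uD^m$ preserves the form of $1+bD^{-1}$, so we may take $U=1+Y$. Divide each $D^j$ on the right by $1+aD^{-1}$. The remainder is a unit of valuation $jr$. The quotient is a sum of terms $D^l$ with coefficients of valuation $(j-l)r$, where $1\le l\le j$ if $j>0$ and $j<l\le0$ if $j<0$. Summing over $j$, we get
$$U=Y'(1+aD^{-1})+u,\qquad v(u-1)>0,$$
$$v_\rho(Y')\ge\min\big(v_r(Y),v_\rho(Y)\big)+\max(0,\rho-r).$$
Choose $b$ so that $(1+bD^{-1})u=u(1+aD^{-1})$. Then
$$(1+bD^{-1})U=\big(u+(1+bD^{-1})Y'\big)(1+aD^{-1}),$$
and the estimate shows that $(1+bD^{-1})Y'$ is small on $I$. This settles $\sigma=-1$.

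For $\sigma=1$, divide $U^{-1}$ on the left. The same argument gives $U^{-1}(1+bD^{-1})=(1+aD^{-1})U''$ with $U''\in\mathcal G_I$. ∎

### 3.3. Proof of Theorem 3.1

The points $0,1,\dots,N-1$ cut the real line into open intervals $J_0,\dots,J_N$. Put $I_i=J_{i-1}\cup\{i-1\}\cup J_i$.

Let $(W_i,\bar W_i)$ represent the $i$-th factor of (2.10). It is obtained from the pair of Proposition 2.2 by the substitution $D\mapsto D/\mathsf Q_i$. Thus $W_i\in\mathcal G_{(-\infty,i-1)}$ and $\bar W_i\in\mathcal G_{(i-1,\infty)}$. Moreover,
$$W_iD^{\alpha_{i-1}}W_i^{-1}\quad\text{and}\quad\mathsf Q_i^{\sigma_i}\bar W_iD^{\alpha_i}\bar W_i^{-1}$$
are the two expansions of $\ell_i=(1+a_iD^{-1})^{\sigma_i}D^{\alpha_{i-1}}$, where $a_i$ is a unit of valuation $i-1$.

**Lemma 3.4.** *There are unique $U_i\in\mathcal G_{I_i}$ and $\Psi_j\in\mathcal G_{J_j}$ such that*
$$\Psi_{i-1}=U_iW_i,\qquad\Psi_i=U_i\bar W_i\qquad(1\le i\le N)\tag{3.3}$$
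*and $(\Psi_0,\Psi_N)$ is a dressing pair. This pair represents $\tau_X$.*

*Proof.* For one factor take $U_1=1$. Suppose the problem is solved for the first $j$ factors. By Lemma 3.2, on $(j-1,j)$ we have
$$\Psi_jW_{j+1}^{-1}=V^{-1}\bar V.$$
Multiply all the previous $U_i$ and $\Psi_i$ on the left by $V$, and put $U_{j+1}=\bar V$. This solves (3.3) for $j+1$ factors.

After a rescaling of $D$, the four matrices in the last display have finitely many nonzero diagonals in each $Q$-degree. Such matrices act projectively on the wedge space [KR], so the displayed identity holds there up to a constant. The sum over $\nu_j$ in (2.10) is therefore represented by the new pair $(V\Psi_0,\bar V\bar W_{j+1})$.

For two solutions, the ratios $U_i'U_i^{-1}$ are one and the same series. This series is both lower unipotent and upper triangular, so it equals $1$. ∎

Put $L_j=C_j\Psi_jD^{\alpha_j}\Psi_j^{-1}$. By (3.3), both $L_{i-1}$ and $L_i$ are expansions of $C_{i-1}U_i\ell_iU_i^{-1}$. Hence
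$$L_jD^{-\alpha}=U_i(1+a_iD^{-1})^{\sigma_i}U_i''\quad(j=i-1,\,i),\qquad U_i''\in\mathcal G_{I_i}.$$

We define $b_1,b_2,\dots$ in turn, writing $S_i=\prod_{l\le i}(1+b_lD^{-1})^{\sigma_l}$. Since $S_{i-1}\in\mathcal G_{I_i}$, Lemma 3.3 applies to $S_{i-1}^{-1}U_i$. It yields $b_i$ such that $S_i^{-1}L_jD^{-\alpha}$ is the same element of $\mathcal G_{I_i}$ for $j=i-1$ and $j=i$. The factors with $l>i$ also belong to $\mathcal G_{I_i}$.

Consequently, the series $S_N^{-1}L_jD^{-\alpha}$ does not depend on $j$. For $j=0$ it is lower unipotent. For $j=N$ it contains no negative powers of $D$, because $\alpha_N=\alpha-\sum\sigma_i$. It therefore equals $1$, and
$$L=C_j\Psi_jD^{\alpha_j}\Psi_j^{-1}\quad\text{on }J_j,\qquad0\le j\le N.\tag{3.4}$$
The cases $j=0$ and $j=N$ give the expansions stated in the theorem.

The expansions (3.4) determine the $b_i$, and their variations determine the variations of the $b_i$. To see this, let $b'\ne b$, and let $j$ be the first index at which $v(b_j'/b_j-1)$ attains its minimum $v_0$. On $J_j$ the quotient of the $j$-th factors differs from $1$ by a term of valuation exactly $v_0$. The other quotients differ from $1$ by terms of higher valuation, so the two products are distinct.

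Finally, at $t=0$ formula (2.9) shows that, up to constants,
$$\Psi_j=G_\alpha\prod_{i\le j}E(D/\mathsf Q_i)^{\sigma_i}\prod_{i>j}E(\mathsf Q_iD^{-1})^{-\sigma_i}\,G_{\alpha_j}^{-1}.$$
The computation following (2.9), applied to each factor, gives
$$LD^{-\alpha}=G_\alpha\prod_i(1+q^{1/2}\mathsf Q_iD^{-1})^{\sigma_i}\,G_\alpha^{-1}.\tag{3.5}$$
This is (3.2). ∎

## 4. The descendant flows as Hamiltonian Lax equations

### 4.1. Fractional powers on an annulus

Write $b_j=\mathsf Q_je^{\xi_j}$ and $\partial=\partial_n$. For the moment we regard the $\xi_j$ as independent fields. A *local expression* is a formal series in the derivatives of the $\xi_j$, ordered by differential degree, whose coefficients are polynomials in the $\xi_j$ and in exponentials of their linear combinations. We put $\operatorname{Tr}=\int\operatorname{Res}$, where the integral denotes the class modulo total derivatives.

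The following lemma adapts the exponential map of [PS] to an annulus.

**Lemma 4.1.** *On $J_i$ one has $L=C_i\exp\alpha_i(\partial+Z)$, where the coefficients of $Z$ are $Q$-series of local expressions. The operators $M_i^k=\exp k(\partial+Z)$, $k\in\mathbb Z$, have coefficients of the same kind. For the symbol of Theorem 3.1, $M_i^k=\Psi_iD^k\Psi_i^{-1}$.*

*Proof.* On $J_i$ we have $L=C_i(1+\text{small})e^\varphi D^{\alpha_i}$, with $\varphi$ linear in the fields. Put
$$Z^0=\frac{\partial}{D^{\alpha_i}-1}\varphi,\qquad \varphi_s=\frac{D^s-1}{D^{\alpha_i}-1}\varphi .$$
Both operators are power series in $\partial$, and $\exp s(\partial+Z^0)=e^{\varphi_s}D^s$.

We look for $Z=Z^0+Y$ with $Y$ small. The exponential is then the series of iterated integrals of $Y(s)=\operatorname{Ad}(e^{\varphi_s}D^s)Y$, which is polynomial in $s$ in each differential degree. Its linear term is
$$\int_0^{\alpha_i}Y(s)\,ds=\alpha_iY+\text{terms of higher differential degree}.$$
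This linear map is invertible, so $Y$ is found uniquely by successive approximations.

For the symbol of Theorem 3.1 the $\xi_j$ are topologically nilpotent by (3.2), and the same argument applies over $\mathcal R$. By (3.4), the solution is $\partial+Z=\Psi_i\partial\Psi_i^{-1}$. ∎

Thus $M_i^k$ is the power $(L/C_i)^{k/\alpha_i}$ taken on $J_i$. Put $H_{i,k}=\frac{\alpha_i}k\operatorname{Tr}M_i^k$.

### 4.2. The hierarchy

**Theorem 4.2.**

1. *For $0\le i\le N$ and $k\ne0$, the equation*
$$\dot L=[(M_i^k)_+,L]\quad\text{on }J_i\tag{4.1}$$
*is equivalent to the Hamiltonian system $\dot\xi_j=\sum_l\mathcal P_{jl}\,\delta H_{i,k}/\delta\xi_l$, where*
$$\mathcal P_{jl}=\frac{D-2+D^{-1}}2\left(\frac{D^\alpha+1}{D^\alpha-1}+\operatorname{sgn}(j-l)\right)-\sigma_j\delta_{jl}\,\frac{D-D^{-1}}2 .\tag{4.2}$$
*All the $H_{i,k}$ are in involution.*

2. *For $0\le i<N$ and $k\geq1$, the derivative of the symbol of Theorem 3.1 in the direction $k\mathsf Q_{i+1}^kc_k^{i+1}$ of the background is given by (4.1).*

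**Remark 4.1.** By Lemma 2.1, the directions in assertion 2 determine the dependence on every descendant variable. Equations (4.1) and the initial value (3.2) therefore determine $L$ on the whole descendant space. They also determine $\partial_n^2F(t_n)$, since the lowest coefficient of $L/C_N$ on $J_N$ is $\exp\big((1-D^{\alpha_N})(D-1)F(t_n)\big)$.

**Remark 4.2.** The Cayley transform of $D^\alpha$ in (4.2) is the correction introduced in [PS]. As the proof shows, it is forced by the constant terms of the gradients.

*Proof of the theorem.* The operator (4.2) is skew and has constant coefficients, so it defines a Poisson bracket.

Put $Z_j=S_j^{-1}M_i^kS_j$, $r_j=\operatorname{Res}Z_j$ and $\eta_j=\delta H_{i,k}/\delta\xi_j$. Differentiating the exponentials of Lemma 4.1 under the trace gives
$$\delta H_{i,k}=\operatorname{Tr}(M_i^k\,\delta L\,L^{-1}).\tag{4.3}$$

Let $T=1+b_jD^{-1}$. Define $Y$ by $(Z_{j-1},Z_j)=(TY,YT)$ if $\sigma_j=1$, and by $(Z_{j-1},Z_j)=(YT,TY)$ if $\sigma_j=-1$. Then (4.3) gives $\eta_j=\sigma_jb_jY_1^{[-1]}$. In both cases
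$$r_j-r_{j-1}=(D-1)\eta_j .$$
Since $M_i^k$ commutes with $L=S_ND^\alpha$, we have $Z_N=D^\alpha Z_0D^{-\alpha}$, and so $r_N=r_0^{[\alpha]}$. Up to a common constant,
$$r_j=\frac{D-1}{D^\alpha-1}\sum_l\eta_l+(D-1)\sum_{l\le j}\eta_l.\tag{4.4}$$

Next, consider the identity
$$(TY)_+T-T(YT)_+=-(TY)_-T+T(YT)_- .$$
Its two sides show that only the power $D^{-1}$ occurs. The equations
$$\frac d{dt}T^{\sigma_j}=(Z_{j-1})_+T^{\sigma_j}-T^{\sigma_j}(Z_j)_+\tag{4.5}$$
therefore preserve the form of $T$. Explicitly,
$$\dot\xi_j=r_{j-1}-r_j^{[-1]}\quad(\sigma_j=1),\qquad\dot\xi_j=r_j-r_{j-1}^{[-1]}\quad(\sigma_j=-1).$$
Equations (4.5) imply (4.1). They are equivalent to it, by the uniqueness of the factors established in Section 3.3. Substituting (4.4), we see that the constant cancels and obtain (4.2).

The series $(Z_l)_+$ converge on $J_j$ for $j\ge i$, and the series $(Z_l)_-$ converge on $J_j$ for $j\le i$. Equation (4.5) can be written with either of them. Hence the flow has Lax form on every $J_j$, and by (4.3) it preserves all the $H_{j,l}$. This proves assertion 1.

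For assertion 2, put $V_j=\dot\Psi_j\Psi_j^{-1}$ and differentiate (3.3). Only the pair $(W_{i+1},\bar W_{i+1})$ varies. Thus $V_0=\dots=V_i$ and $V_{i+1}=\dots=V_N$ as series. The first of these series contains only negative powers of $D$, and the second only nonnegative ones.

By (2.6), the varying pair obeys (2.4), up to a constant in the second equation. The right-hand side of that equation is a polynomial in $D$. So $V_{i+1}$ converges on $J_i$ as well, and there
$$V_{i+1}-V_i=\Psi_iD^k\Psi_i^{-1}+\mathrm{const}.$$
It follows that $V_i=-(M_i^k)_-$. Then (3.4) gives $\dot L=[V_i,L]$, which is (4.1). ∎

## 5. Integer degree and the rational reductions of the Toda hierarchy

Let $X=Y_{a,b}$, where $a\ge1$, $b\ge0$, and fix an integer $m\ge0$ with $b+m>0$. The circle action of [BCRR] corresponds to $\alpha=a+m$, so that $\alpha_a=m$ and $\alpha_N=b+m$. In this section the background is an arbitrary polynomial in $z$ with coefficients in nonlocalized equivariant cohomology. We call a series *regular* if none of its coefficients has a pole at $\alpha=a+m$.

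**Theorem 5.1.** *The series $\tau_X$ is regular; when $b=0$, this holds after multiplication by the exponential of a linear form in $\bar p$ independent of $n$ and $p$. Its value at $\alpha=a+m$ is a tau function of the 2D Toda hierarchy. For all values of the Toda times and of the descendant variables, the Lax operators $L_1=WDW^{-1}$ and $L_2=\bar WD^{-1}\bar W^{-1}$ satisfy*
$$L_1^{a+m}=D^mAB^{-1},\qquad L_2^{b+m}=C_N\,BA^{-1}D^{-m},$$
*with $A$ and $B$ as in (1.1).*

**Remark 5.1.** The constant $C_N$ is absorbed by rescaling $L_2$ and its times. The factor allowed for $b=0$ does not affect the Lax operators. At $p=\bar p=0$ the tau function is $\exp F(t_n)$. Theorem 5.1 is thus the conjecture of [BCRR], with the identification of times given by (2.5).

For $a=b=1$, $m=0$ we get the conjecture of [B], with $c_k^1=-\varepsilon[P_1]/(1-kz)$. In general $\Delta_k$ may vanish at $\alpha=a+m$ while the corresponding correlator has a pole. The dependence on $p_k$ is then given by the limit.

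*Proof of the theorem.* We begin with the correlators.

**Lemma 5.2.** *Correlators of the background, the $c_k^1$ and, if $b\ge1$, the $\bar c_k^{\,N}$ are regular.*

*Proof.* The noncompact invariant curves of $X$ have weights $\pm1$, $\alpha_0$ and $-\alpha_N$. None of these vanishes at $\alpha=a+m$, so the fixed loci of the circle in the moduli spaces are compact. Localization with respect to the circle shows that ordinary descendant invariants are regular.

Now add insertions $[P_1]/(u_j-\psi)$. On each fixed locus of the full torus which contributes, $\psi$ is either nilpotent or equal to some $\alpha_1/d$. The correlator is therefore a rational function of the $u_j$, with a denominator
$$\prod_ju_j^M\prod_{d\le M}(u_j-\alpha_1/d)$$
for some $M$. Its expansion at infinity consists of ordinary invariants. Hence the numerator has regular coefficients.

Put $u_j=\alpha_0/k$. A factor of the denominator vanishes at $\alpha=a+m$ only if $d=k(a+m-1)/(a+m)$. Then $1\le d\le k-1$, and $\Delta_k(\alpha_0,-\alpha_1)$ contains the factor
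$$d-\frac{k\alpha_1}{\alpha_0}=\frac{dk}{\alpha_0}\Big(\frac{\alpha_0}k-\frac{\alpha_1}d\Big),$$
which cancels it.

If $b\ge1$, then $\alpha_{N-1}=\alpha_N-1$, and the insertions at $P_N$ are treated simultaneously in the same way. The unstable terms of (2.5) which involve these insertions are regular by inspection. ∎

Suppose that $b\ge1$. Then $\tau_X$, $W$, $\bar W$ and both expansions of $L$ are regular, so the Toda equations specialize. It remains to specialize the numerator and denominator of $L$. By Theorem 3.1,
$$\Lambda:=LD^{-\alpha}=\sum_{j\geq0}\Lambda_jD^{-j}=A'B'^{-1},$$
where $A'$ and $B'$ are polynomials in $D^{-1}$ of degrees $a$ and $b$ with constant term $1$. Write $B'=\sum_lD^{-l}\beta_l$, and put $\Lambda_j=0$ for $j<0$. The relation $\Lambda B'=A'$ gives the linear system
$$\sum_{l=0}^b\Lambda_{r-l}^{[r]}\,\beta_l=0,\qquad a<r\le a+b,\qquad\beta_0=1 .$$

We evaluate its determinant at $t=p=\bar p=0$ by (3.5). Up to invertible row and column factors coming from $G_\alpha$, it is the Toeplitz determinant of the ordinary rational function $\prod_i(1+q^{1/2}\mathsf Q_iu)^{\sigma_i}$. That determinant is the resultant
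$$\pm\prod_{i\le a<j}q^{1/2}(\mathsf Q_i-\mathsf Q_j),$$
whose inverse is regular. By Cramer's rule $B'$ is regular as a series in $t,p,\bar p$, and so is $A'=\Lambda B'$. By (3.5), their coefficients of $D^{-b}$ and $D^{-a}$ have regular inverses.

Both expansions in Theorem 3.1 therefore specialize. They give the asserted relations with $D^mA=A'D^{a+m}$ and $B=D^{-a-m}B'D^{a+m}$.

Suppose finally that $b=0$, and work at $p=\bar p=0$. By Lemma 5.2, the operator $W$, the polynomial symbol $L$ and the coefficient $\bar w_0$ are regular. Consider the equation
$$L\bar W'=C_N\bar W'D^{\alpha_N},\qquad \bar w_0'=\bar w_0 .$$
It determines $\bar w_j'/\bar w_0$ recursively, by inversion of $D^{\alpha_N}-1$. Since $\alpha_N$ specializes to $m\ne0$, this operator is surjective on polynomials in $n$ with regular coefficients. Hence there is a regular solution $\bar W'$.

The series $\bar W^{-1}\bar W'$ commutes with $D^{\alpha_N}$, so it has constant coefficients. Replacing $\bar W$ by $\bar W'$ therefore multiplies $\tau_X$ by the exponential of a linear form in $\bar p$. The new series is represented by a regular pair and has the same Lax operators, and we may specialize it. ∎
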